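\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ddc}{dd^c}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Toep}{\mathsf{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\NS}{NS}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}

\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

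\title[Weak geodesics with a given initial tangent]{Uniqueness and Nonuniqueness of Weak Geodesics with a Given Initial Tangent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that \(C^{1,1}\) geodesics in the space of K\"ahler potentials are
determined by their initial tangents on every polarized manifold, and more
generally for every K\"ahler class in the real N\'eron--Severi space. No
nondegeneracy is assumed. On a compact Riemann surface, continuity already
implies uniqueness. Boundedness does not: every K\"ahler class on every compact
K\"ahler manifold contains a metric from which a continuum of bounded geodesic
rays issue with the same initial tangent.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Geodesics in the space of K\"ahler potentials of a compact K\"ahler manifold
\((X,\omega)\) solve a homogeneous complex Monge--Amp\`ere equation
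\cite{Semmes92,Donaldson99}. Two K\"ahler potentials are always joined by a
weak geodesic of class \(C^{1,1}\) \cite{Chen00,CTW17}. This geodesic need not
be \(C^2\) \cite{LV13,DL12}, and its slices may degenerate on open sets
\cite{XY26}. For the initial value problem, Rubinstein--Zelditch \cite{RZ17}
proved uniqueness among nondegenerate \(C^3\) solutions, using the
Monge--Amp\`ere foliation.

Question~5.1 of \cite{Darvas26} asks whether two bounded weak geodesics with
\[
 u_0=v_0=0,\qquad \dot u_0=\dot v_0
\]
must coincide, and singles out the \(C^{1,1}\) case as open. Question~5.2 asks
whether a model potential of positive mass is determined by its zero-contact
set. Xiao \cite[Theorems~A and~B]{Xiao26} answered both questions in the
negative on \((\CP^1,\omega_{\mathrm{FS}})\), with rays that are only known to
be bounded. We extend this nonuniqueness to all compact K\"ahler manifolds, and
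we show that it disappears under the regularity which geodesics between
K\"ahler potentials actually have.

\subsection{Uniqueness}

We call a geodesic \(C^{1,\bar1}\) if its complex Hessian in space and time is
bounded. Every \(C^{1,1}\) geodesic is of this class. Let \(\NS(X)_\RR\) be the
real span of the first Chern classes of holomorphic line bundles. It contains
every polarization, and every K\"ahler class when \(H^{2,0}(X)=0\).

\begin{thmA}[Uniqueness of \(C^{1,\bar1}\) geodesics]
Suppose that \([\omega]\in\NS(X)_\RR\). Let \((u_t)\) and \((v_t)\),
\(0\leq t\leq a\), be \(C^{1,\bar1}\) geodesics with \(u_0=v_0=0\) and
\(\dot u_0=\dot v_0\). Then \(u_t=v_t\) for all \(t\in[0,a]\).
\end{thmA}

In particular, for such classes a K\"ahler potential is determined by the
initial tangent of the geodesic that joins \(0\) to it.

Theorem~A is proved in Section~\ref{sec:uniqueness}. In the smooth case one
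argues that the leaves of the two foliations have the same boundary values.
Here no foliation is available, and we replace the leaves by coherent states
moved along geodesics of Hermitian norms, as in \cite{PS06}. Berndtsson
\cite{Ber09b} compared the generator \(\Lambda\) of such a geodesic with the
Toeplitz operator \(k\Toep\) of \(k\dot u_0\); see also \cite{Fin25}. We show
that their difference has trace norm \(O(k^n)\), whereas each of them has trace
norm of order \(k^{n+1}\) in general. This produces a weight that couples the two
Monge--Amp\`ere currents and charges the diagonal of \(X\times X\) at \(t=0\).
A capacity estimate then shows that this mass cannot leave the diagonal. The
use of Bergman kernels along the Monge--Amp\`ere current goes back to
Berman--Berndtsson \cite{BB17}, and \(L^2\) estimates on a positive current to
Berndtsson--Sibony \cite{BS02}.

In dimension one much less regularity is needed.

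\begin{thmB}[Uniqueness of continuous geodesics on curves]
Let \(X\) be a compact Riemann surface. Let \(u\) and \(v\) be weak geodesics,
continuous on \([0,a]\times X\), with \(u_0=v_0=0\) and \(\dot u_0=\dot v_0\)
almost everywhere. Then \(u=v\).
\end{thmB}

Theorem~B is proved in Section~\ref{sec:curves}. It shows that the two rays of
\cite{Xiao26} cannot both be continuous, and those rays show that continuity
cannot be weakened to boundedness.

\subsection{Nonuniqueness}

We say that \(\omega\) is \emph{flat near a point} if \(\omega=\ddc|z|^2\) in
some coordinate ball. Such forms are \(C^0\)-dense in every K\"ahler class, as
one sees by cutting off the Taylor remainder of a local potential.

\begin{thmC}[Nonuniqueness in every dimension]
Let \((X,\omega)\) be a compact K\"ahler manifold with \(\omega\) flat near a
point. There are pairwise distinct bounded weak geodesic rays
\((u^\theta_t)_{t\geq0}\), \(\theta\in[0,1)\), which start at zero and have the
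same Lipschitz initial tangent at every point of \(X\). They satisfy
\(u^\theta_t\neq u^0_t\) for all \(\theta>0\) and all \(t>0\). There is also a
continuum of distinct model potentials of positive mass with the same
zero-contact set.
\end{thmC}

Theorem~C is proved in Section~\ref{sec:nonuniqueness}. Its one-dimensional
building block is the construction of \cite{Xiao26}, and the disk packing behind
it already appears in Wolff's series \cite{Wolff21}.

Two cases of Question~5.1 are not settled here. The proof of Theorem~A needs
holomorphic line bundles and does not cover K\"ahler classes outside
\(\NS(X)_\RR\). In dimension at least two, we also do not know whether
continuity suffices.

\subsection*{Structure of the paper}

Section~\ref{sec:preliminaries} collects facts on Legendre duality and on
calculus along Monge--Amp\`ere currents. Section~\ref{sec:weights} constructs
the coherent-state weights used in Section~\ref{sec:uniqueness}.
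Sections~\ref{sec:curves} and~\ref{sec:nonuniqueness} are independent of
Sections~\ref{sec:weights} and~\ref{sec:uniqueness}.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Geodesics and Legendre duality}

Throughout, \(X\) is connected of dimension \(n\),
\(\ddc=i\partial\bar\partial\), and \(\omega_\varphi=\omega+\ddc\varphi\).
Powers of \(\omega_\varphi\) are non-pluripolar products. Put
\[
 S=\{s=t+ir:0<t<a\}.
\]
We view a path \((u_t)\) as a function on \(S\times X\) independent of \(r\),
and write \(\Omega_u=\omega+\ddc u\) on \(S\times X\). The bounded weak geodesic
with given endpoints is the largest path with \(\Omega_u\geq0\) whose limits at
\(t=0\) and \(t=a\) lie below those endpoints. It satisfies
\(\Omega_u^{n+1}=0\), and it is convex and uniformly Lipschitz in \(t\).

A \emph{model potential} is an \(\omega\)-psh function \(\varphi\leq0\) that
equals the upper envelope of all nonpositive \(\omega\)-psh functions bounded
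above by \(\varphi+O(1)\). A \emph{maximal test curve} is a family
\((\psi_\tau)_{\tau\in\RR}\), pointwise concave, decreasing and upper
semicontinuous in \(\tau\), equal to \(0\) for \(\tau\ll0\) and to \(-\infty\)
for \(\tau\gg0\), whose members are model potentials or identically
\(-\infty\).

\begin{thm}[{\cite{RWN14,Darvas17}; see \cite[Theorem~4.1 and Section~5]{Darvas26}}]
\label{thm:legendre}
The formulas \(u_t=\sup_\tau(\psi_\tau+t\tau)\) and
\(\psi_\tau=\inf_{t>0}(u_t-t\tau)\) give a bijection between maximal test
curves and bounded weak geodesic rays from zero. Moreover,
\(\{\dot u_0\geq\tau\}=\{\psi_\tau=0\}\).
\end{thm}

\begin{prop}[Contact sets]\label{prop:contact}
Let \(\varphi\) and \(\varphi'\) be \(\omega\)-psh.
\begin{enumerate}
\item If \(\varphi\leq0\), then
\(\one_{\{\varphi=0\}}\omega_\varphi^n=\one_{\{\varphi=0\}}\omega^n\).
\item If \(\varphi\) is a model potential, then \(\omega_\varphi^n\) is carried
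by \(\{\varphi=0\}\). The converse holds if \(\varphi\leq0\) and
\(\omega_\varphi^n\neq0\).
\item If \(\varphi\leq\varphi'\), then
\(\one_{\{\varphi=\varphi'\}}\omega_\varphi^n\leq
\one_{\{\varphi=\varphi'\}}\omega_{\varphi'}^n\).
\end{enumerate}
\end{prop}

Parts (1) and (2) are \cite[Theorem~1 and Corollary~3.4]{DNT21}, and part~(3)
is \cite[Lemma~4.5]{DDL21}.

\subsection{Calculus along Monge--Amp\`ere currents}\label{sec:calculus}

Let \(u,v\) be \(C^{1,\bar1}\) geodesics from zero, and scale \(\omega\) so that
\(\int_X\omega^n=1\). Write \(\cW=\bigcap_{p<\infty}W^{2,p}_{\mathrm{loc}}\), so
that \(\cW\subset C^1\). By elliptic regularity \(u,v\in\cW\). The function
\(u\) is continuous on \([0,a]\times X\), so \(t\mapsto\omega_{u_t}^n\) is
weakly continuous. Also
\begin{equation}\label{eq:basic}
 \omega_{u_t}\leq C\omega,\qquad |u_t-t\dot u_0|\leq Ct^2 ,
\end{equation}
and the same holds for \(v\).

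We use the following closed positive currents of bidimension \((1,1)\), all with
bounded coefficients: the current \(1\) on \(S\), the currents \(\Omega_u^n\)
and \(\Omega_v^n\) on \(S\times X\), and
\[
 R=\Omega_u^n(s,z)\wedge\Omega_v^n(s,z')\quad\text{on }S\times X\times X.
\]
The geodesic equations give
\(\Omega_u(s,z)\wedge R=\Omega_v(s,z')\wedge R=0\). For any one of these
currents \(T\), which will be clear from the context, define the measures
\[
 \Gamma(F,G)=dF\wedge d^cG\wedge T,\qquad
 \Gamma(F)=\Gamma(F,F),\qquad
 \Delta F=\ddc F\wedge T .
\]
The form \(\Gamma\) is symmetric and nonnegative, and the usual chain rules hold
almost everywhere. Since \(T\) is closed,
\(\int\varphi\,\Delta F=-\int\Gamma(\varphi,F)\) for \(F\in\cW\) and compactly
supported Lipschitz \(\varphi\). When all functions are independent of \(r\),
integrals and supports are taken over \(S/i\ZZ\).

Let \(p\) be the projection \((s,z,z')\mapsto(s,z')\), and put
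\[
 \langle F\rangle(s,z')=\int_XF(s,z,z')\,\omega_{u_t}^n(z)=p_*(F\,\Omega_u^n).
\]
Pushforward commutes with \(d\) and \(d^c\). Hence \(\langle F\rangle\) is
locally Lipschitz, or in \(\cW\), whenever \(F\) is. For \(\lambda\) a function
of \((s,z')\), and with \(T=\Omega_v^n\) on the left and \(T=R\) on the right,
\begin{equation}\label{eq:push}
\begin{gathered}
 \Delta\langle F\rangle=p_*\Delta F,\qquad
 \Gamma(\langle F\rangle,\lambda)=p_*\Gamma(F,\lambda),\\
 \Gamma(\langle F^2\rangle)\leq4\langle F^2\rangle\,p_*\Gamma(F).
\end{gathered}
\end{equation}
The last formula follows from the second and the Cauchy--Schwarz inequality. The
same formulas hold for the projection \(S\times X\to S\), with integration
against \(\omega_{u_t}^n\) or \(\omega_{v_t}^n\).

\begin{defn}
A nonnegative \(F\in\cW\) is \emph{log-subharmonic} on \(T\) if
\begin{equation}\label{eq:logsub}
 \Delta F\geq2\Gamma(F,\lambda)-F\,\Gamma(\lambda)
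 \qquad\text{for all locally Lipschitz }\lambda .
\end{equation}
\end{defn}

Taking \(\lambda=0\), and then \(\lambda=\log(F+\epsilon)\) with
\(\epsilon\to0\), gives
\[
 \Delta F\geq0,\qquad \Gamma(F)\leq F\,\Delta F.
\]
Condition \eqref{eq:logsub} holds if \(\Delta\log F\geq0\) on \(\{F>0\}\),
because the first and second derivatives of \(F\) vanish almost everywhere on
\(\{F=0\}\). In particular it holds on \(R\) if
\(\ddc\log F\geq-C(\Omega_u+\Omega_v)\). Being linear in \(F\), it is preserved
by integration over parameters and by fibre integration.

\begin{lem}[Caccioppoli inequalities]\label{lem:cacc}
Let \(F\in\cW\) satisfy \(\Delta F\geq0\), and let \(W\) be Lipschitz with
compact support.
\begin{enumerate}
\item If \(F\leq-1\), then \(\int W^2\,\Gamma(\log(-F))\leq4\int\Gamma(W)\).
\item If \(|F|\leq\kappa\) on \(\{W\neq0\}\), then
\(\int W^2\Delta F\leq8\kappa\int\Gamma(W)\).
\end{enumerate}
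\end{lem}

\begin{proof}
For (1), test \(\Delta F\geq0\) against \(-W^2/F\) and apply Cauchy--Schwarz.
For (2), testing against \(W^2(F+\kappa)\) gives
\(\int W^2\Gamma(F)\leq16\kappa^2\int\Gamma(W)\). Now use
\(\int W^2\Delta F=-2\int W\,\Gamma(W,F)\).
\end{proof}

\section{Coherent-state weights}\label{sec:weights}

In this section and the next, \(u\) and \(v\) are as in Theorem~A, and
\(f=\dot u_0=\dot v_0\). The constants \(C,c,c_0,c_1>0\) depend only on
\((X,\omega,a,u,v)\). Any further dependence is shown by subscripts.

\begin{setup}[Quantization]\label{setup:quantization}
Since \([\omega]\in\NS(X)_\RR\), the manifold \(X\) is projective, and \(\omega\)
is a real linear combination of curvature forms of Hermitian holomorphic line
bundles. Multiply the coefficients by \(k\), take integer parts, and twist by a
fixed sufficiently positive bundle. This gives Hermitian holomorphic line
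bundles \(L_k\) of curvature \(k\omega+\theta_k\), where \(\theta_k\) is bounded
in \(C^\infty\) and
\[
 -\Ric\omega\leq\theta_k\leq A\omega
\]
for a constant \(A>0\). On \(E=H^0(X,L_k)\), put
\[
 \|\sigma\|_t^2=\int_X|\sigma|^2e^{-ku_t}\omega^n .
\]
Traces and adjoints refer to \(\|\cdot\|_0\). Define self-adjoint operators
\(\Lambda\) and \(\Toep\) by
\[
 \|\sigma\|_a^2=(e^{-a\Lambda}\sigma,\sigma)_0,\qquad
 (\Toep\sigma,\sigma)_0=\int_Xf|\sigma|^2\omega^n .
\]
Thus \(\|e^{s\Lambda/2}\sigma\|_t=\|\sigma\|_0\) when \(t=0\) or \(t=a\). Let
\((\sigma_j)\) be an orthonormal basis of \((E,\|\cdot\|_0)\), and let
\(K_x=\sum_j\overline{\sigma_j(x)}\,\sigma_j\) be the coherent state at \(x\),
defined up to a phase. Put
\begin{align*}
 U_x(s,z)&=k^{-2n}\,|(e^{s\Lambda/2}K_x)(z)|^2\,e^{-(k+A)u_t(z)},\\
 b(t,z)&=k^n\int_XU_x(s,z)\,\omega^n(x)
 =k^{-n}\sum_j|(e^{t\Lambda/2}\sigma_j)(z)|^2\,e^{-(k+A)u_t(z)},\\
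 m_x(s)&=k^n\int_XU_x(s,\cdot)\,\omega_{u_t}^n,\qquad
 m(t)=\int_Xm_x(s)\,\omega^n(x)=\int_Xb(t,\cdot)\,\omega_{u_t}^n .
\end{align*}
Superscripts \(u\) and \(v\) distinguish the objects built from the two
geodesics. The norm \(\|\cdot\|_0\), the states \(K_x\) and the operator
\(\Toep\) are common to both.
\end{setup}

Since \(\ddc\log U_x\geq-(k+A)\Omega_u\), the function \(U_x\) is
log-subharmonic on \(\Omega_u^n\). Hence \(m_x\) is log-subharmonic on \(S\) and
\(m\) is convex. We need three further facts.

First, \(b(0,\cdot)\) converges in \(C^\infty(X)\) to a positive constant as
\(k\to\infty\). This is the Bergman kernel expansion for sequences of line
bundles whose curvatures divided by \(k\) equal \(\omega+O(1/k)\) in
\(C^\infty\) \cite[Theorem~0.1]{CLMM}. In particular \(\|K_x\|_0^2\leq Ck^n\)
and \(\dim E\leq Ck^n\).

Second, \(k\Omega_u+\theta_k+\Ric\omega\geq0\). By positivity of direct images
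(\cite{Ber09a}, and \cite{BP08,PT18} for nonsmooth weights), the logarithm of
the dual norm \(\|\xi(s)\|_t\) is subharmonic for every holomorphic map
\(\xi\colon S\to E^*\).

Third, by \eqref{eq:basic} the function
\(\log(|\sigma|^2e^{-ku_t})+Ck|\cdot-z|^2\) is psh in coordinates near \(z\).
The submean inequality therefore gives, for \(j=1,2\),
\begin{equation}\label{eq:submean}
 \bigl(|\sigma|^2e^{-ku_t}\bigr)^j(z)\leq
 Ck^n\int_{B(z,k^{-1/2})}\bigl(|\sigma|^2e^{-ku_t}\bigr)^j\omega^n .
\end{equation}

\begin{lem}[Trace estimate]\label{lem:trace}
For large \(k\), the functions \(b\), \(U_x\) and \(m_x\) are bounded by \(C\).
Moreover,
\[
 \int_0^{a/2}m''(t)\,dt\leq C,\qquad \|\Lambda-k\Toep\|_{\tr}\leq Ck^n,
\]
where \(\|\cdot\|_{\tr}\) is the trace norm.
\end{lem}

\begin{proof}
For \(t=0\) and \(t=a\), the sections \(e^{t\Lambda/2}\sigma_j\) are orthonormal
for \(\|\cdot\|_t\), so \eqref{eq:submean} gives \(b\leq C\). The function
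\(u+(k+A)^{-1}\log b\) is \(\omega\)-psh on \(S\times X\). By maximality of
\(u\), it follows that \(b\leq C\) everywhere. Cauchy--Schwarz then gives
\(U_x\leq k^{-n}\|K_x\|_0^2\,b\leq C\). The function \(m_x\) is bounded and
subharmonic on \(S\) and continuous up to \(\partial S\). On \(\partial S\) it
is at most \(Ck^{-n}\|K_x\|_0^2\), by \eqref{eq:basic}. Hence \(m_x\leq C\).

Next we follow \cite[Section~3]{Ber09b}. For \(\xi\in E^*\), the three-lines
theorem gives \(\|\xi\circ e^{-s\Lambda/2}\|_t\leq\|\xi\|_0\). Thus
\(\|\sigma\|_0\leq\|e^{t\Lambda/2}\sigma\|_t\) for all \(\sigma\), with equality
at \(t=0\). Differentiating at \(t=0\) yields
\begin{equation}\label{eq:positive}
 \Lambda-k\Toep\geq0 .
\end{equation}

Finally we compute \(m'(0^+)\). Integration by parts gives
\[
 \int_Xb(0,\cdot)(\omega_{u_t}^n-\omega^n)
 =\sum_{j=0}^{n-1}\int_Xu_t\,\ddc b(0,\cdot)\wedge
   \omega_{u_t}^j\wedge\omega^{n-1-j}=O(t),
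\]
uniformly in \(k\). For fixed \(k\), the quotient \((b(t,\cdot)-b(0,\cdot))/t\)
converges uniformly, by \eqref{eq:basic}. The integral of its limit against
\(\omega^n\) is \(k^{-n}\tr(\Lambda-(k+A)\Toep)\). Therefore
\[
 m'(0^+)=k^{-n}\tr(\Lambda-k\Toep)+O(1).
\]
By \eqref{eq:positive}, \(m'(0^+)\geq-C\). Since \(m\) is convex and
\(0\leq m\leq C\), we also have \(m'(0^+)\leq m'(a/2)\leq C\). Both estimates
follow.
\end{proof}

The next lemma says that the two families of weights overlap along the line
\(t=0\).

\begin{lem}[Boundary overlap]\label{lem:overlap}
Put \(Q(r,z)=k^n\int_XU^u_x(ir,z)\,U^v_x(ir,z)\,\omega^n(x)\). There is
\(c_0>0\) such that, for large \(k\) and all \(r\in\RR\),
\[
 \int_X(c_0-Q(r,\cdot))_+\,\omega^n\leq C|r|^{1/2}.
\]
\end{lem}

\begin{proof}
We may assume \(0<|r|\leq a/2\). Put
\(q(s,z)=k^n\int_XU^v_x(s,z)^2\,\omega^n(x)\). We have
\(U^v_x(0,z)=k^{-2n}|K_z(x)|^2\) and \(U^v_z(0,z)=b(0,z)^2\). So
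\eqref{eq:submean} with \(j=2\) gives \(q(0,\cdot)\geq c_0\) for some
\(c_0>0\). On the current \(\Omega_v^n\), Cauchy--Schwarz and
Lemma~\ref{lem:trace} give
\[
 \Gamma(q)\leq4\Bigl(k^n\!\int_X(U^v_x)^3\,\omega^n(x)\Bigr)
 \Bigl(k^n\!\int_X\Delta U^v_x\,\omega^n(x)\Bigr)\leq C\Delta b^v .
\]
Let \(Y(s)=\int_X(c_0-q(s,\cdot))_+^2\,\omega_{v_t}^n\). This function is
continuous on \(\overline S\), and \(Y(0)=0\). By \eqref{eq:push},
\[
 |\nabla\sqrt Y|^2\leq C\,(m^v)''(t)\quad\text{almost everywhere on }S.
\]
The right side does not depend on \(r\). The resulting bound for the variation
of \(\sqrt Y\) therefore holds on every horizontal segment, and on almost every
vertical one. Choose a generic \(t\in(0,|r|)\) with \((m^v)''(t)\leq C/|r|\),
and join \(0\) to \(ir\) through \(t\) and \(t+ir\). Lemma~\ref{lem:trace} gives
\(\sqrt{Y(ir)}\leq C|r|^{1/2}\), whence
\[
 \int_X(c_0-q(ir,\cdot))_+\,\omega^n\leq C|r|^{1/2}.
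\]

It remains to compare \(Q\) with \(q\). Let
\(D=e^{ir\Lambda^u/2}-e^{ir\Lambda^v/2}\), a difference of unitary operators.
Since \(\Toep\) is the same for \(u\) and \(v\), Duhamel's formula and
Lemma~\ref{lem:trace} give
\[
 \tr(D^*D)\leq2\|D\|_{\tr}\leq|r|\,\|\Lambda^u-\Lambda^v\|_{\tr}\leq C|r|k^n .
\]
Using \(U^v_x\leq C\) and \(\int_X\|DK_x\|_0^2\,\omega^n(x)=\tr(D^*D)\), we
obtain
\[
 \int_X|Q(r,\cdot)-q(ir,\cdot)|\,\omega^n
 \leq Ck^{-n}\int_X\|DK_x\|_0\|K_x\|_0\,\omega^n(x)\leq C|r|^{1/2}.
 \qedhere
\]
\end{proof}

\section{Uniqueness of \texorpdfstring{\(C^{1,\bar1}\)}{C1,1} geodesics}
\label{sec:uniqueness}

The main point is that the mixed Monge--Amp\`ere measure of the two geodesics
vanishes.

\begin{prop}\label{prop:mixed}
Under the hypotheses of Theorem~A, \(\Omega_u\wedge\Omega_v^n=0\) on
\(S\times X\).
\end{prop}

\begin{proof}
Fix a smooth function \(\chi(t)\) with \(0\leq\chi\leq1\) and compact support in
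\((0,t_2)\), where \(t_2<a\). We choose further parameters in the following
order: \(\delta>0\) small, then \(\epsilon>0\) small, then \(M\geq3\) large, and
finally \(k\) large.

\step{Step 1: the coupling weight.}
Let \(P(s)=\delta/(\pi|s+\delta|^2)\), so that
\(\int_\RR P(t+ir)\,dr=\delta/(t+\delta)\). Define
\[
 \Pi(t,z,z')=k^{2n}\int_\RR\int_XP(s)\,U^u_x(s,z)\,U^v_x(s,z')\,\omega^n(x)\,dr,
 \qquad s=t+ir .
\]
This function is log-subharmonic on \(R\). It is strictly positive, since the
two factors \(U_x\) vanish only for \(x\) in proper analytic subsets. By
Lemma~\ref{lem:trace}, \(\langle\Pi\rangle\leq C\). Hence
\[
 N(t)=\int_X\langle\Pi\rangle\,\omega_{v_t}^n
 =\int_\RR\int_XP\,m^u_x\,m^v_x\,\omega^n(x)\,dr
\]
is convex and bounded by \(C\). For log-subharmonic functions \(F_1,F_2,F_3\) on
\(S\), the inequalities \(\Gamma(F_i)\leq F_i\Delta F_i\) imply
\[
 \Delta(F_1F_2F_3)\leq3(F_2F_3\Delta F_1+F_1F_3\Delta F_2+F_1F_2\Delta F_3).
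\]
It follows that
\[
 N''\leq C\Bigl((m^u)''+(m^v)''+\Bigl(\frac{\delta}{t+\delta}\Bigr)''\Bigr).
\]
By Lemma~\ref{lem:trace}, \(\int_0^{a/2}N''\,dt\leq C/\delta\). Since
\(N'(a/2)\geq-C\), we obtain
\begin{equation}\label{eq:N}
 N(0)-N(t)\leq Ct/\delta\qquad(0\leq t\leq a/2).
\end{equation}

To measure the distance to the diagonal, embed \(X\) in projective space. In
homogeneous coordinates \(Z,Z'\) of \(z,z'\), put
\[
 g=\log\frac{|Z\wedge Z'|^2}{|Z|^2|Z'|^2}-A_1\bigl(u_t(z)+v_t(z')\bigr)-A_2,
 \qquad
 G=-\log(e^g+e^{-M}).
\]
For suitable constants \(A_1\) and \(A_2\) we have \(g\leq-2\) and
\(\ddc g\geq-A_1(\Omega_u+\Omega_v)\). Also \(g=2\log\dist(z,z')+O(1)\). Thus
\(G\in\cW\), \(1\leq G\leq M\), and
\(\ddc(-G)\geq-A_1(\Omega_u+\Omega_v)\). In particular \(\Delta G\leq0\) on
\(R\), and \(\Pi e^{-G/M}\) is log-subharmonic on \(R\).

\step{Step 2: mass near the diagonal at small times.}
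Put \(B=\langle\Pi(1-e^{-G/M})\rangle\), so that \(0\leq B\leq C\). If \(k\) is
large in terms of \(M\), then \(1-e^{-G/M}\geq1/2\) whenever
\(\dist(z,z')\leq k^{-1/2}\). Applying \eqref{eq:submean} to
\(U^u_x(ir,\cdot)\) gives
\[
 B(0,z')\geq c_1\int_\RR P(ir)\,Q(r,z')\,dr .
\]
Let \(c=c_0c_1\) and
\(\Theta(t)=\int_X(c-B(t,\cdot))_+^2\,\omega_{v_t}^n\). Since \(P(ir)\,dr\) is a
probability measure, Lemma~\ref{lem:overlap} yields
\[
 \Theta(0)\leq C\int_\RR P(ir)|r|^{1/2}\,dr\leq C\delta^{1/2}.
\]
Since \(\Delta\langle\Pi e^{-G/M}\rangle\geq0\), we have
\(\Delta B\leq\Delta\langle\Pi\rangle\). Therefore
\[
 \Delta(c-B)_+^2\geq-2(c-B)_+\Delta B\geq-2c\,\Delta\langle\Pi\rangle .
\]
So \(\Theta+2cN\) is convex. It is also continuous on \([0,a]\) and takes values
in \([0,C]\), so it exceeds its initial value by at most \(Ct\). Together with
\eqref{eq:N}, this gives
\begin{equation}\label{eq:Theta}
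 \Theta(t_1)\leq C\delta^{1/2},\qquad t_1:=\delta^2 .
\end{equation}
We take \(\delta\) so small that \(t_1\leq a/2\) and \(\chi\) is supported in
\([t_1,t_2]\).

\step{Step 3: a cutoff of small energy.}
Fix a smooth \(\beta_0\colon\RR\to[0,1]\) equal to \(0\) on \((-\infty,1/4]\)
and to \(1\) on \([1/2,\infty)\). Put
\[
 \beta=\beta_0\Bigl(\frac{\log G}{\log M}\Bigr),\qquad
 H=\langle\Pi\beta^2\rangle\leq C.
\]
Since \(1-e^{-G/M}\leq\beta^2+M^{-1/2}\), we have \(H\geq B-c/4\) for large
\(M\). By \eqref{eq:Theta},
\begin{equation}\label{eq:start}
 \omega_{v_{t_1}}^n\bigl(\{H(t_1,\cdot)<c/2\}\bigr)\leq C\delta^{1/2}.
\end{equation}

Let \(\xi(t)\) be any smooth function with compact support in \((0,a)\). Since
\(N\leq C\),
\[
 \int\xi^2\,\frac{\Gamma(\Pi)}{\Pi}\leq\int\xi^2\Delta\Pi
 =\int\Pi\,\Delta(\xi^2)\leq C_\xi .
\]
Hence \(\int\Gamma(\xi\sqrt\Pi)\leq C_\xi\). Apply Lemma~\ref{lem:cacc}(1) with
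\(F=-G\) and \(W=\xi\sqrt\Pi\), and then \eqref{eq:push}. This gives
\begin{equation}\label{eq:energies}
 \int\xi^2\,\Pi\,\Gamma(\beta)\leq\frac{C_\xi}{(\log M)^2},\qquad
 \int\Gamma(\xi\beta\sqrt\Pi)\leq C_\xi,\qquad
 \int\xi^2\,\Gamma(H)\leq C_\xi .
\end{equation}

\step{Step 4: propagation to later times.}
We show that \(H\) is so nearly log-subharmonic that the set where it is very
small has small capacity. Choose a smooth \(\zeta(t)\), depending only on
\(t_1\) and \(t_2\), with compact support in \((0,a)\) and equal to \(1\) on
\([t_1,t_2]\). For \(0<\epsilon<\min\{1,c/2\}\), put
\[
 \lambda=\log(H+\epsilon),\qquad \ell=C_1-\lambda,\qquad
 \varphi=\zeta^2e^{-\lambda}/\ell ,
\]
where the constant \(C_1\) is chosen so that \(\ell\geq1\). Testing
\eqref{eq:logsub} for \(\Pi\) against \(\varphi\beta^2\) gives
\[
 -\int\Gamma(\Pi,\varphi\beta^2)\geq
 \int\varphi\beta^2\bigl(2\Gamma(\Pi,\lambda)-\Pi\,\Gamma(\lambda)\bigr).
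\]
Write \(\beta^2d\Pi=d(\Pi\beta^2)-2\Pi\beta\,d\beta\) and push forward by
\eqref{eq:push}. The terms containing \(d\beta\) are multiples of
\[
 \int\varphi\beta\,\Gamma(\Pi,\beta),\qquad
 \int\Pi\beta\,\Gamma(\beta,\varphi),\qquad
 \int\varphi\Pi\beta\,\Gamma(\beta,\lambda).
\]
By Cauchy--Schwarz and Step~3, with \(\xi=1\) on the support of \(\zeta\), each
is at most \(C_{\delta,\epsilon}/\log M\) in absolute value. Thus, on
\(\Omega_v^n\),
\[
 -\int\Gamma(H,\varphi)\geq
 \int\varphi\bigl(2\Gamma(H,\lambda)-H\,\Gamma(\lambda)\bigr)
 -\frac{C_{\delta,\epsilon}}{\log M}.
\]
Now \(dH=e^\lambda d\lambda\) and \(H\leq e^\lambda\). So the integral on the
right is at least \(\int\zeta^2\Gamma(\lambda)/\ell\), while the left side
equals
\[
 \int\zeta^2\Bigl(\frac1\ell-\frac1{\ell^2}\Bigr)\Gamma(\lambda)
 -2\int\frac{\zeta}{\ell}\,\Gamma(\lambda,\zeta).
\]
The terms \(\int\zeta^2\Gamma(\lambda)/\ell\) cancel. Cauchy--Schwarz then
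gives, for \(M\) large in terms of \(\delta\) and \(\epsilon\),
\begin{equation}\label{eq:capacity}
 \int\zeta^2\,\Gamma(\log\ell)\leq4\int\Gamma(\zeta)+1= C_\delta .
\end{equation}
This constant does not depend on \(\epsilon\).

Let \(\eta\) equal \(1\) where \(H\leq\epsilon\), equal \(0\) where
\(H\geq c/2\), and be affine in \(\log\ell\) in between. The values of
\(\log\ell\) at \(H=\epsilon\) and at \(H=c/2\) differ by an amount that tends
to infinity as \(\epsilon\to0\). By \eqref{eq:capacity}, we can fix
\(\epsilon\), depending only on \(\delta\), so that
\begin{equation}\label{eq:eta}
 \int\zeta^2\,\Gamma(\eta)\leq\delta .
\end{equation}
Put \(J(t)=\int_X\eta^2\,\omega_{v_t}^n\). By \eqref{eq:push} and
\eqref{eq:eta}, \(\int_{t_1}^{t_2}|(\sqrt J)'|^2\,dt\leq C\delta\). With
\eqref{eq:start} this yields
\begin{equation}\label{eq:J}
 J(t)\leq C\delta^{1/2}\qquad(t_1\leq t\leq t_2).
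\end{equation}

\step{Step 5: vanishing of the mixed measure.}
Let \(w=u-v\). On \(\Omega_v^n\) we have
\(\Delta w=\Omega_u\wedge\Omega_v^n\geq0\). Since
\(1\leq\eta^2+H/\epsilon\),
\begin{equation}\label{eq:split}
 \int\chi^2\Delta w\leq\int\chi^2\eta^2\Delta w
 +\frac1\epsilon\int\chi^2H\,\Delta w .
\end{equation}
The function \(w\) is Lipschitz over the support of \(\chi\), so
\(\int\chi^2\Gamma(w)\leq C_\chi\). By \eqref{eq:eta} and \eqref{eq:J},
\[
 \int\chi^2\eta^2\Delta w=-2\int\chi\eta\,\Gamma(\chi\eta,w)
 \leq C_\chi\Bigl(\int\Gamma(\chi\eta)\Bigr)^{1/2}\leq C_\chi\delta^{1/4}.
\]
For the last term of \eqref{eq:split}, consider \(F=w(t,z')-w(t,z)\) on \(R\).
The geodesic equations give
\[
 \Delta F=\bigl(\Omega_u(s,z')+\Omega_v(s,z)\bigr)\wedge R
 \geq\Omega_u(s,z')\wedge R\geq0 .
\]
Where \(\chi\beta\neq0\) we have \(G\geq M^{1/4}\), and hence
\(|F|\leq\kappa:=C_\chi\exp(-M^{1/4}/2)\). Lemma~\ref{lem:cacc}(2) and
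\eqref{eq:energies} give
\[
 \int\chi^2H\,\Delta w\leq\int\chi^2\beta^2\,\Pi\,\Delta F\leq C_\chi\kappa .
\]
For large \(M\) we have \(\kappa/\epsilon\leq\delta\). Therefore
\(\int\chi^2\,\Omega_u\wedge\Omega_v^n\leq C_\chi\delta^{1/4}\). Since
\(\delta\) and \(\chi\) are arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Let \(w=u-v\). By Proposition~\ref{prop:mixed} and \eqref{eq:push}, the function
\(t\mapsto\int_Xw_t\,\omega_{v_t}^n\) is affine. It is \(O(t^2)\) by
\eqref{eq:basic}, so it vanishes. Exchanging \(u\) and \(v\) shows that
\(\int_Xw_t\,\omega_{u_t}^n=0\) as well. Subtracting and integrating by parts,
we find
\[
 \int_Xdw_t\wedge d^cw_t\wedge\Xi=0,\qquad
 \Xi=\sum_{j=0}^{n-1}\omega_{u_t}^j\wedge\omega_{v_t}^{n-1-j}.
\]
By Cauchy--Schwarz, \(\ddc w_t\wedge\Xi=0\), that is,
\(\omega_{u_t}^n=\omega_{v_t}^n\). Bounded \(\omega\)-psh functions with the
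same Monge--Amp\`ere measure differ by a constant \cite{Blocki03}. This constant
is zero, because \(\int_Xw_t\,\omega_{v_t}^n=0\).
\end{proof}

\section{Continuous geodesics on Riemann surfaces}\label{sec:curves}

Let \(n=1\), and let \(u\) be a continuous geodesic from zero. For
\(0\leq t_1<t_2\leq a\), the function \(\min_{t_1\leq t\leq t_2}(u_t-t\tau)\) is
the largest \(\omega\)-psh function below both \(u_{t_1}-t_1\tau\) and
\(u_{t_2}-t_2\tau\) \cite[Corollary~2.2]{DR16}. By balayage, its curvature is
carried by the set where it touches one of these two obstacles. Put
\[
 \psi_\tau=\min_{0\leq t\leq a}(u_t-t\tau),\qquad
 K_\tau=\{\psi_\tau=u_a-a\tau\},\qquad
 \mu_\tau=\one_{K_\tau}\omega_{\psi_\tau}.
\]
The function \(\psi_\tau(x)\) is jointly continuous, \(K_\tau\) is closed, and
\(\{\psi_\tau=0\}=\{\dot u_0\geq\tau\}\). Let \(T_\tau(x)\) be the largest \(t\)
at which the minimum is attained. Then \(-T_\tau\) is the right derivative of
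\(\psi_\tau\) in \(\tau\), and \(K_\tau=\{T_\tau=a\}\). The function \(T_\tau\)
is continuous at every point outside the set \(\Sigma_\tau\) where the minimizer
is not unique.

Call \(\tau\) \emph{regular} if \(\{\dot u_0=\tau\}\) has area zero. This
excludes only countably many values. Since
\(K_\tau\cap\{\psi_\tau=0\}\subset\{\dot u_0=\tau\}\),
Proposition~\ref{prop:contact}(1) gives
\begin{equation}\label{eq:decomposition}
 \omega_{\psi_\tau}=\one_{\{\dot u_0>\tau\}}\omega+\mu_\tau
 \qquad\text{for regular }\tau .
\end{equation}
The functions \(\psi_\tau+a\tau\) increase with \(\tau\) and are at most
\(u_a\). By Proposition~\ref{prop:contact}(3), the measures \(\mu_\tau\)
increase with \(\tau\).

\begin{lem}[Stationary points]\label{lem:stationary}
Fix a closed coordinate square in \(X\). For almost every \(\tau\), almost every
horizontal segment and almost every vertical segment of the square misses
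\(\Sigma_\tau\).
\end{lem}

\begin{proof}
For rational \(0\leq t_1<t_2\leq a\), let \(Z\) be the closed set of points
\(x\) such that \(t\mapsto u_t(x)\) is affine on \([t_1,t_2]\). Put
\(h=(u_{t_2}-u_{t_1})/(t_2-t_1)\). Then \(\Sigma_\tau\) is the countable union
of the sets \(Z\cap\{h=\tau\}\), so it suffices to treat one of them.

We claim that \(\nabla h=0\) almost everywhere on \(Z\). The functions
\(u_{t_1}\) and \(u_{t_2}\) lie in \(W^{1,2}\), so they are differentiable in
the \(L^1\) sense at almost every point. Let \(x\in Z\) be such a point, and put
\(\tau=h(x)\). The \(\omega\)-psh function
\(\phi=\min_{t_1\leq t\leq t_2}(u_t-t\tau)\) lies below
\(u_{t_1}-t_1\tau\) and \(u_{t_2}-t_2\tau\), and all three agree at \(x\). Its
mean over the disk of radius \(\rho\) about \(x\) is therefore at most
\(\phi(x)-c|\nabla h(x)|\rho+o(\rho)\), with \(c>0\). The same mean is at least
\(\phi(x)-C\rho^2\). Hence \(\nabla h(x)=0\).

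On almost every segment \(I\), the function \(h\) is thus absolutely continuous,
with derivative zero almost everywhere on \(Z\cap I\). So \(h(Z\cap I)\) is a
null set. Fubini's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Let \(f=\dot u_0\), and let \(\tau_*\) be its essential supremum. Fix a regular
\(\tau<\tau_*\) at which \(\mu^u_\tau(X)\) and \(\mu^v_\tau(X)\) are
differentiable, and at which Lemma~\ref{lem:stationary} holds for both geodesics
in a finite family of squares whose interiors cover \(X\). Almost every
\(\tau<\tau_*\) qualifies. For regular \(\tau'>\tau\), put
\(D=(\psi_\tau-\psi_{\tau'})/(\tau'-\tau)\), for either geodesic. Then
\(0\leq D\leq a\), and \(D\to T_\tau\) pointwise as \(\tau'\downarrow\tau\). By
\eqref{eq:decomposition},
\begin{equation}\label{eq:D}
 (\tau'-\tau)\,\ddc D=\one_{\{\tau<f\leq\tau'\}}\omega-(\mu_{\tau'}-\mu_\tau).
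\end{equation}
Hence
\[
 \int_XdD\wedge d^cD\leq a\,\frac{\mu_{\tau'}(X)-\mu_\tau(X)}{\tau'-\tau}
\]
stays bounded. So \(T_\tau\in W^{1,2}\), and \(D\to T_\tau\) weakly in
\(W^{1,2}\).

\step{Step 1: harmonic continuation.}
A compact subset of \(X\setminus(K^u_\tau\cup K^v_\tau)\) misses
\(K^u_{\tau'}\cup K^v_{\tau'}\) when \(\tau'\) is close to \(\tau\). By
\eqref{eq:D}, \(D^u-D^v\) is harmonic in the interior of such a subset. Hence
\(T^u_\tau-T^v_\tau\) is harmonic on \(X\setminus(K^u_\tau\cup K^v_\tau)\). Both
\(T^u_\tau\) and \(T^v_\tau\) vanish almost everywhere on \(\{f>\tau\}\).

Let \(O\) be the union of the components of
\(X\setminus(K^u_\tau\cup K^v_\tau)\) that meet \(\{f>\tau\}\) in positive area.
Then \(O\) is nonempty, it contains almost all of \(\{f>\tau\}\), and
\(T^u_\tau=T^v_\tau\) on \(O\). At a point of \(\partial O\), one of the two
functions equals \(a\). By continuity, both equal \(a\) on
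\(\partial O\setminus(\Sigma^u_\tau\cup\Sigma^v_\tau)\).

\step{Step 2: the complement of \(O\).}
For either geodesic, put \(\phi=(a-T_\tau)\one_{X\setminus O}\geq0\). Almost
every coordinate segment misses \(\Sigma^u_\tau\cup\Sigma^v_\tau\). On almost
every such segment, \(a-T_\tau\) is absolutely continuous and vanishes on
\(\partial O\). It follows that \(\phi\in W^{1,2}\) and
\(d\phi=-\one_{X\setminus O}\,dT_\tau\).

Since \(\phi=0\) almost everywhere on \(\{f>\tau\}\) and
\(\mu_{\tau'}\geq\mu_\tau\), equation \eqref{eq:D} gives
\(\int_Xd\phi\wedge d^cD\geq0\). In the limit,
\[
 0\leq\int_Xd\phi\wedge d^cT_\tau=-\int_Xd\phi\wedge d^c\phi .
\]
So \(\phi\) is constant, and it vanishes on \(O\). Hence
\(T^u_\tau=a=T^v_\tau\) almost everywhere outside \(O\).

\step{Step 3: conclusion.}
We have shown that \(T^u_\tau=T^v_\tau\) almost everywhere, for almost every
\(\tau<\tau_*\). Since \(\psi^u_\tau=\psi^v_\tau=0\) for \(\tau\ll0\),
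integration in \(\tau\) gives \(\psi^u_{\tau_*}=\psi^v_{\tau_*}\).

For \(\tau>\tau_*\), the measure \(\omega_{\psi^u_\tau}\) is carried by
\(K^u_\tau\), by \eqref{eq:decomposition}. The function
\(\phi=u_a-a\tau-\psi^u_\tau\geq0\) vanishes there, so
\[
 \int_Xd\phi\wedge d^c\phi=\int_X\phi\,(\omega_{\psi^u_\tau}-\omega_{u_a})\leq0 .
\]
Thus \(\phi=0\). Letting \(\tau\downarrow\tau_*\) gives
\(u_a=\psi^u_{\tau_*}+a\tau_*\), and likewise for \(v\). Hence \(u_a=v_a\), and
\(u=v\).
\end{proof}

\section{Nonuniqueness in every dimension}\label{sec:nonuniqueness}

Suppose that \(\omega=\ddc|z|^2\) on a neighborhood of the closed coordinate
ball of radius \(\tau_0\), and fix \(0<\rho<\tau_0\). By the Vitali covering
theorem, there are disjoint closed disks in \(\{0<|\zeta|<\rho\}\subset\CC\),
with centers \(p_j\) and radii \(\rho_j\), that cover this set up to area zero.
Necessarily \(\sup_j|p_j|=\rho\). Put
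\[
 h_0(\zeta)=\log\frac{|\zeta|^2}{\rho^2},\qquad
 h_1(\zeta)=\sum_j\frac{\rho_j^2}{\rho^2}\log\frac{|\zeta-p_j|^2}{\rho^2}.
\]
Both functions are subharmonic. The mean value property on each disk gives
\(h_1=h_0\) on \(\{|\zeta|\geq\rho\}\). Hence \(h_0,h_1\leq0\) on
\(\{|\zeta|\leq\rho\}\).

For \(\theta\in[0,1)\), let \(\kappa(\tau)=\theta(\tau-\rho)_+^2\). For
\(0<\tau\leq\tau_0\), define
\[
 q^\theta_\tau(\zeta)=
 \begin{cases}
 (\tau^2-\kappa)h_0+\kappa h_1
 +\tau^2\bigl(1+\log(\rho^2/\tau^2)\bigr)-|\zeta|^2,&|\zeta|<\tau,\\
 0,&|\zeta|\geq\tau,
 \end{cases}
\]
where \(\kappa h_1\) means \(0\) if \(\kappa=0\). Put \(q^\theta_\tau=0\) for
\(\tau\leq0\) and \(q^\theta_\tau=-\infty\) for \(\tau>\tau_0\). We regard these
as functions on a flat elliptic curve \(Y\) containing the closed disk of radius
\(\tau_0\).

\begin{lem}[Flat form of the test curves of {\cite{Xiao26}}]\label{lem:flat}
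The family \((q^\theta_\tau)\) is a maximal test curve on \(Y\). For
\(0<\tau\leq\tau_0\), one has \(\{q^\theta_\tau<0\}=\{|\zeta|<\tau\}\).
\end{lem}

\begin{proof}
If \(|\zeta|\geq\rho\) or \(\tau\leq\rho\), then for \(\tau>|\zeta|\)
\[
 q^\theta_\tau(\zeta)=\tau^2\log\frac{|\zeta|^2}{\tau^2}+\tau^2-|\zeta|^2,
 \qquad
 \partial_\tau q^\theta_\tau(\zeta)=2\tau\log\frac{|\zeta|^2}{\tau^2}.
\]
This expression vanishes to first order at \(|\zeta|=\tau\). It is negative,
decreasing and concave in \(\tau\) for \(\tau>|\zeta|\).

Now let \(|\zeta|<\rho\leq\tau\). The coefficients \(\tau^2-\kappa\) and
\(\kappa\) are convex and nondecreasing, and they multiply nonpositive numbers.
The term \(\tau^2(1+\log(\rho^2/\tau^2))\) is concave and decreasing. So
\(q^\theta_\tau(\zeta)\) is concave and decreasing here too. At \(\tau=\rho\),
the two pieces join with equal derivatives if \(h_0(\zeta)\) and \(h_1(\zeta)\)
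are finite. At the remaining points the function may drop to \(-\infty\) just
after \(\tau=0\) or \(\tau=\rho\), which preserves concavity and upper
semicontinuity.

Finally, \(\ddc(|\zeta|^2+q^\theta_\tau)\) is the flat form on
\(\{|\zeta|\geq\tau\}\), plus atoms at the poles \(0\) and \(p_j\). Its
non-pluripolar part is nonzero and is carried by \(\{q^\theta_\tau=0\}\). By
Proposition~\ref{prop:contact}(2), \(q^\theta_\tau\) is a model potential.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Let \(y^\theta_t\) be the ray on \(Y\) dual to \((q^\theta_\tau)\). On \(Y^n\),
the path
\[
 y^\theta_t(z_1)+y^0_t(z_2)+\dots+y^0_t(z_n)
\]
is a geodesic ray, since its space-time curvature is a sum of \(n\) positive
currents whose squares vanish. Its Legendre transform is the sup-convolution of
the \(n\) test curves. For \(0<\tau\leq\tau_0\) this is
\[
 \psi^\theta_\tau(z)=\max\Bigl\{q^\theta_{\tau_1}(z_1)
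 +\sum_{i\geq2}q^0_{\tau_i}(z_i):\ \tau_i\geq0,\ \sum_i\tau_i=\tau\Bigr\}.
\]
By Lemma~\ref{lem:flat}, \(\psi^\theta_\tau\) is negative exactly on
\(\{\sum_i|z_i|<\tau\}\), and zero elsewhere. By Theorem~\ref{thm:legendre}, it
is a model potential on \(Y^n\). So its Monge--Amp\`ere measure vanishes on
\(\{\sum_i|z_i|<\tau\}\).

This set lies in the flat ball of \(X\). We may therefore transfer
\(\psi^\theta_\tau\) to \(X\), extending it by zero. By
Proposition~\ref{prop:contact}(1) and (2), it is a model potential of positive
mass on \(X\). Setting \(\psi^\theta_\tau=0\) for \(\tau\leq0\) and
\(\psi^\theta_\tau=-\infty\) for \(\tau>\tau_0\) gives a maximal test curve on
\(X\). Let \(u^\theta\) be the dual ray. By Theorem~\ref{thm:legendre},
\[
 \dot u^\theta_0=\min\Bigl\{\sum_i|z_i|,\ \tau_0\Bigr\}
\]
in the ball, and \(\dot u^\theta_0=\tau_0\) outside it, for every \(\theta\).

Since \(q^0_\tau(0)=-\infty\) for \(\tau>0\), we have
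\(\psi^\theta_\tau(\zeta,0,\dots,0)=q^\theta_\tau(\zeta)\). Since
\(h_1\neq h_0\), for each \(\tau\in(\rho,\tau_0]\) the model potentials
\(\psi^\theta_\tau\) are pairwise distinct, although they have the same
zero-contact set. Hence the rays \(u^\theta\) are pairwise distinct.

Finally, let \(\theta>0\) and \(t>0\). Choose \(j\) with
\(2\rho\log(\rho^2/|p_j|^2)<t\). Then the concave function
\(\tau\mapsto q^0_\tau(p_j)+t\tau\) is strictly increasing at \(\tau=\rho\),
whereas \(q^\theta_\tau(p_j)=-\infty\) for \(\tau>\rho\). Therefore, at the
point \((p_j,0,\dots,0)\),
\[
 u^\theta_t=\max_{\tau\leq\rho}\bigl(q^0_\tau(p_j)+t\tau\bigr)<u^0_t .\qedhere
\]
\end{proof}

\end{document}
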